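# Cycles with modulus compute relative motivic cohomology and relative K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be an effective Cartier divisor on a smooth variety $X$ over a perfect field. We identify the pro-system of Binda–Saito motivic complexes with modulus $mD$, integrally and in all weights, in terms of the motivic cohomology of Elmanto–Morrow. We construct an Atiyah–Hirzebruch spectral sequence from cycles with modulus to the pro-groups $K_n(X,mD)$, and prove Beilinson–Lichtenbaum and Geisser–Levine theorems with modulus. In characteristic zero we compute all additive higher Chow groups of smooth affine schemes.

## 1. Introduction

Let $k$ be a perfect field, $X$ a smooth equidimensional $k$-variety, $D$ an effective Cartier divisor, and $j:U=X\setminus D\to X$ the inclusion. Put $\square=\mathbb A^1$, with faces $0$ and $1$.

The complex $z^q(X|D,\bullet)$ of Binda–Saito [BS] is the subcomplex of Bloch's cubical complex of $U$ spanned by the integral $V\subset U\times\square^n$ satisfying the *modulus condition*: on the normalization of the closure of $V$ in $X\times(\mathbb P^1)^n$, one has $D\le\sum_i\{t_i=\infty\}$. Its homology is $CH^q(X|D,n)$. The complex of Zariski or Nisnevich sheaves $\mathbb Z(q)_{X|D}=z^q(-|D,\bullet)[-2q]$ has hypercohomology $H^i_M(X|D,\mathbb Z(q))$. Additive higher Chow groups are the special case
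$$TCH^q(A,n+1;m)=CH^q(A[x]\,|\,x^{m+1},n).$$

The motivating problem of the subject, going back to Bloch–Esnault [BE], is to show that these cycles describe relative $K$-theory. The main previous results are the following.

- The case $q=1$ is computed in [BS].
- The groups $TCH^n(-,n;m)$ of fields and regular semi-local rings are big de Rham–Witt forms [BE, Rü, KP2].
- If $D_{\rm red}$ has simple normal crossings, Rülling–Saito [RS] identify the top group $H^{q+\dim X}_M$ using relative Milnor $K$-theory.
- Iwasa–Kai construct Chern classes [IK1]. They also compare $CH^*(X|D,0)$ with $K_0(X,D)$ up to bounded torsion when $D$ has an affine neighbourhood [IK2].
- Gupta–Krishna [GK1, GK2] map higher zero-cycles to $\{K_n(X,mD)\}_m$, and obtain pro-isomorphisms for truncated polynomial rings. They state the construction of a spectral sequence as an open problem.

In characteristic $p$, logarithmic de Rham–Witt sheaves vanishing along $D$ have served as a substitute for the mod $p^r$ motivic complex [JSZ, RR], and Ren [Re] determined their structure. To my knowledge they had not been shown to compute the cycle complex in any weight $q\ge2$.

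Let $\mathbb Z(q)^{\rm mot}$ be the motivic cohomology of Elmanto–Morrow [EM]. Let $\mathbb Z(q)^{\rm mot}_{(X,D)}$ be the fibre of $\mathbb Z(q)^{\rm mot}_X\to\mathbb Z(q)^{\rm mot}_D$, as a complex of sheaves on $X$. Unless specified, the results hold in both topologies.

**Theorem A.** *For all $q\ge0$, the towers $\{\mathbb Z(q)_{X|mD}\}_m$ and $\{\tau^{\le q}\mathbb Z(q)^{\rm mot}_{(X,mD)}\}_m$ are connected by a natural zigzag of maps inducing pro-isomorphisms on all cohomology sheaves. If $D_{\rm red}$ has simple normal crossings, the truncation is unnecessary, and for all $i$*
$$\{H^i_M(X|mD,\mathbb Z(q))\}_m\cong\{H^i_{\rm mot}(X,mD;\mathbb Z(q))\}_m .$$

**Theorem B.** *For every $D$ there is a spectrum $K(X|D)$ with a strongly convergent, rationally degenerate spectral sequence*
$$E_2^{i,j}=H_M^{i-j}(X|D,\mathbb Z(-j))\Longrightarrow K_{-i-j}(X|D),$$
*natural in $D$, such that $\{K_n(X|mD)\}_m\cong\{K_n(X,mD)\}_m$ for all $n\ge0$.*

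*If $X$ is affine and $D$ is principal, there is also such a spectrum and spectral sequence with $CH^q(X|D,n)$ in place of $H_M^{2q-n}(X|D,\mathbb Z(q))$. In that case*
$$\{CH^q(X|mD,n)_{\mathbb Q}\}_m\cong\{K_n(X,mD)^{(q)}_{\mathbb Q}\}_m .$$

**Theorem C.** *(1) If $\ell$ is invertible in $k$, and $\epsilon:X_{\text{ét}}\to X_{\rm Nis}$ is the change of sites, then on $X_{\rm Nis}$*
$$\mathbb Z/\ell(q)_{X|D}\simeq\tau^{\le q}R\epsilon_*\,j_!\mu_\ell^{\otimes q}.$$

*(2) If $\operatorname{char}k=p>0$, then $\{\mathbb Z/p^r(q)_{X|mD}\}_m$ is pro-equivalent to*
$$\{\ker(W_r\Omega^q_{X,\log}\to W_r\Omega^q_{mD})[-q]\}_m .$$

When $D_{\rm red}$ has simple normal crossings, this last tower is pro-isomorphic to the tower $W_r\Omega^q_{(X,-mD),\log}[-q]$ of [RR, Re]; see [Re, §1].

**Theorem D.** *(1) If $\operatorname{char}k=0$ and $A_0$ is a localization of a smooth $k$-algebra, then for all $m,n\ge1$*
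$$TCH^q(A_0,n;m)\cong\begin{cases}(\Omega^{n-1}_{A_0/\mathbb Q})^{\oplus m}&q=n,\\0&q\ne n.\end{cases}$$

*(2) In any characteristic, if $A_0$ is regular, semi-local and essentially of finite type over $k$, then $\{TCH^q(A_0,n;m)\}_m=0$ for $q\ne n$.*

Part (2) answers [GK1, Question 1.6]. Part (1) shows that towers cannot be avoided in the comparison with $K$-theory. For $X=\mathbb A^1_{\mathbb Q}$ and $D=2\{0\}$, every $CH^q(X|D,2)$ vanishes, whereas $K_2(X,D)\cong\mathbb Q$.

The proofs start by reading the modulus condition as saying that a cycle avoids a certain localization $T_n$ of $U\times\square^n$, which we call the tube. A localization theorem then expresses $z^q(X|D,\bullet)$, for each fixed $D$, through the ordinary motivic cohomology of the tubes (§3). The tubes in turn come from a cubical resolution of $\mathcal O_D$ (§4).

## 2. Conventions

**Cubical objects.** Our cubical objects are functorial for faces, projections, permutations, $t\mapsto1-t$ and $(t_1,t_2)\mapsto t_1t_2$. The complex of a cubical abelian group is taken modulo degenerate elements. By [Le3, Lemma 1.6], it is quasi-isomorphic to the subcomplex of chains with all faces but a fixed one equal to zero. In particular, every homology class has a *spherical* representative, meaning one whose faces all vanish.

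For a cubical complex or spectrum $F_\bullet$, let $|F_\bullet|$ be the homotopy colimit over faces and projections. For complexes this is the total complex modulo degenerate elements. There is a spectral sequence $H_a(\pi_bF_\bullet)\Rightarrow\pi_{a+b}|F_\bullet|$. A newly added cubical coordinate is denoted $\tau$.

**Towers.** A tower of groups $(M_m)$ is *null* if, for some $c$, all maps $M_{cm}\to M_m$ vanish. A *pro-equivalence* is a map whose cone has null homotopy groups.

Our towers depend on a ring $A$ and an element $f$. We always require $c$ to be independent of $(A,f)$, though it may depend on the degree, weight and coefficients. Pro-equivalences therefore pass to filtered colimits and can be checked on stalks. They are preserved by hypercohomology on $X$, and by realization of uniformly bounded below cubical objects.

**Motivic cohomology.** Fix $q$. Let $L$ be the left Kan extension of weight $q$ motivic cohomology from smooth algebras over the prime field to all algebras. It commutes with filtered colimits, lies in cohomological degrees $\le2q$, and is the usual theory on ind-smooth algebras.

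For a local ring $C$, one has $L(C)=\tau^{\le q}\mathbb Z(q)^{\rm mot}(C)$ and $H^qL(C)=\widehat K^M_q(C)$ [EM, §1]. The latter group is generated by symbols [Ke, Theorem 13]. Hence $H^qL$ preserves surjections of local rings.

**General position.** Cycles on regular schemes are pulled back by the Tor formula whenever the inverse image has the expected codimension. This is functorial. We use the following dimension count.

(GP) *Let $k$ be infinite, $G$ open in an affine space, $\Phi:G\times Y'\to Y$ a flat map of varieties, and $V\subset Y$ locally closed of codimension $\ge q$. Then $\Phi_g^{-1}(V)$ has codimension $\ge q$ for general $g\in G(k)$.*

## 3. The tube formula

Let $X=\operatorname{Spec}A$ be smooth and $D=\operatorname{div}f$. For $a\in\mathbb N^n$ put $|a|=\max a_i$. Inside $A[t_1,\dots,t_n]$ define
$$B_n=\bigoplus_af^{|a|}A\,t^a,\qquad J_n=\bigoplus_af^{\max(1,|a|)}A\,t^a .$$
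The elements $ft_S=f\prod_{i\in S}t_i$, for $S\subset\{1,\dots,n\}$, generate $B_n$ as an $A$-algebra and $J_n$ as an ideal. We have $B_n/J_n=A/f$. The ring $B_n$ is normal, since for $n\ge1$ it equals $\bigcap_iA[t_1,\dots,ft_i,\dots,t_n]$.

Let $R_n=(1+J_n)^{-1}B_n$, and let $H_n$ be the henselization of $B_n$ along $J_n$. Put
$$T_n=\operatorname{Spec}R_n[1/f]\subset U\times\square^n,\qquad T_n^h=\operatorname{Spec}H_n[1/f].$$
These depend only on the ideal $(f)$. We write $R_n(f)$, and so on, when $f$ varies.

A $U$-morphism $\phi:U\times\square^m\to U\times\square^n$ maps $T_m$ into $T_n$ if $\phi^*(ft_S)\in J_m$ for all $S$. This holds under the following condition.

(Ad) *Some coordinates of $\phi$ lie in $B_m$. The remaining ones are polynomials over $A$, of degree $\le1$ in each variable, in pairwise disjoint sets of variables.*

In particular, all the objects just defined are cubical.

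**Lemma 3.1.** *An integral closed $V\subset U\times\square^n$ satisfies the modulus condition if and only if $V\cap T_n=\emptyset$.*

*Proof.* The condition fails exactly when some valuation $v$ of $k(V)$, nonnegative on $A$, has $v(f)>\sum_i\max(0,-v(t_i))$. This says that $v(ft_S)>0$ for all $S$. Such a valuation exists exactly when $J_n$ generates a proper ideal in the image of $B_n\to k(V)$. Equivalently, no element of $1+J_n$ vanishes on $V$. ∎

Let $z_n(U)$ and $z_n(T)$ be the groups of codimension $q$ cycles on $U\times\square^n$ and on $T_n$ that meet all faces properly. By the lemma, $z^q(X|D,\bullet)$ is the kernel of $z_\bullet(U)\to z_\bullet(T)$.

**Theorem 3.2.** *The cokernel of $z_\bullet(U)\to z_\bullet(T)$ is acyclic.*

We adapt Bloch's subdivision method [Bl]. Its monomial maps do not preserve tubes, but they do when the subdivision points are $f$-adically close to the vertices. Kai [Ka] uses high powers of $f$ similarly for translations. The Hilbert scheme argument in Step 2 follows [Te].

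*Proof.* We may assume $k$ infinite, by using push-forward along finite extensions of $\ell$-power degree for two primes $\ell$. Call a cycle *extendable* if it comes from $z_\bullet(U)$. Let $Z\in z_n(T)$ have extendable faces. We must show that $Z$ bounds in the cokernel.

*Step 1: formal subdivision.* Take indeterminates $c_j,c'_j$ for $1\le j\le n$, and put $d_j=1-c'_j$. An *$m$-cube* is an $n$-tuple $\phi$ of polynomials in $s_1,\dots,s_m$ over $\mathbb Z[c,c']$. It is a *boundary cube* if some $\phi_j$ is $0$ or $1$. Let $\mathcal C$ be the complex spanned by cubes, modulo degenerate cubes and boundary cubes. Put
$$[u,v]=(1-s)u+sv,\qquad\sigma(u,v,w)=(1-s_1)u+s_1(1-s_2)v+s_1s_2w.$$
Then $\partial\sigma(u,v,w)=\pm([u,v]+[v,w]-[u,w])$. Hence the identity cube is homologous in $\mathcal C$ to the product
$$\kappa=\prod_{j=1}^n\big([0,c_j]+[c_j,d_j]-[1,d_j]\big).$$
The homology is a sum of products of the edges appearing here, the edge $[0,1]$, and the squares $\sigma(0,c_j,1)$ and $\sigma(c_j,1,d_j)$.

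A *pattern* is a nondegenerate cube each of whose coordinates has one of the types
$$\text{(L) }c_j\cdot(\text{monomial}),\qquad\text{(R) }1-c'_j\cdot(\text{monomial}),\qquad\text{(M) }(1-s_i)c_j+s_id_j .$$
The monomial $1$ is allowed. A variable used in a coordinate of type M must occur in no other coordinate. Every other variable has a nonzero *exponent vector* in $\mathbb N^n$, recording its exponents in the $n$ coordinates. Patterns span a subcomplex $\mathcal P\subset\mathcal C$ containing the cycle $\kappa$.

For a finite set $W\subset\mathbb Z^n$, call a pattern *$W$-small* if each $w\in W$ is either $\ge0$ on all its exponent vectors or $\le0$ on all of them. These patterns span a subcomplex $\mathcal P_W$. We claim that $\mathcal P_W\to\mathcal P$ is a quasi-isomorphism.

Filter by the number of coordinates of type M. Setting a non-M variable to $0$ gives a boundary cube, so the graded differential just deletes exponent vectors, with signs. The graded complex splits according to the types of the coordinates and the order of the M-variables.

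Fix these data, and let $I$ be the set of non-M coordinates. If $I=\emptyset$, every pattern is small. Otherwise, let $C$ be the set of lattice points of a nonzero rational convex cone in $\mathbb R^I_{\ge0}$. Let $\Gamma_W(C)$ be spanned by the $W$-small patterns with exponent vectors in $C$. It suffices to show that every $\Gamma_W(C)$ is acyclic, which we do by induction on $W$.

For $W=\emptyset$, prefixing a new variable with a fixed nonzero exponent vector in $C$ is a contraction, up to sign. Adding to $W$ a vector $w$ that does not change sign on $C$ changes nothing. If $w$ does change sign, the cones $C^+,C^-,C^0$ cut out by $w\ge0$, $w\le0$, $w=0$ are all nonzero, and
$$0\to\Gamma_W(C^0)\to\Gamma_W(C^+)\oplus\Gamma_W(C^-)\to\Gamma_{W\cup\{w\}}(C)\to0$$
is exact. This proves the claim.

*Step 2: choice of $W$.* Fix an assignment of types, with $I$ as above, and put $Y=U\times\square^{I^c}$. Embed $\mathbb T=\mathbb G_m^I$ in $\square^I$, using the coordinate $t_j$ for type L and $1-t_j$ for type R. Let $V$ be the intersection of $Y\times\mathbb T$ with the closure of the support of $Z$. Let $\bar V$ be its closure in $\bar Y\times(\mathbb P^1)^I$, where $\bar Y$ is a projective closure of $Y$.

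In a $\mathbb T$-equivariant projective embedding of the Hilbert scheme, the map $g\mapsto[g^{-1}\bar V]$ has the form $g\mapsto[\sum_wg^wv_w]$, with finitely many nonzero weight vectors $v_w$. Let $W$ consist of all differences of these weights, for all assignments of types.

Consider a $W$-small pattern with $l$ non-M variables, whose monomials define $\alpha:\mathbb G_m^l\to\mathbb T$. The Laurent monomials $\alpha(s)^w$ are totally ordered by divisibility. Dividing by the least one extends $s\mapsto[\alpha(s)^{-1}\bar V]$ to $\mathbb A^l$. The universal family therefore gives a closed subset
$$\mathcal V\subset Y\times\mathbb T\times\mathbb A^l$$
all of whose fibres over $\mathbb A^l$ have codimension $\ge q$. It contains every $(y,u,s)$ with $s\in\mathbb G_m^l$ and $(y,u\alpha(s))\in V$.

*Step 3: specialization.* By Step 1, we can write $\mathrm{id}-\kappa'=\partial\beta$ in $\mathcal C$, with $\kappa'\in\mathcal P_W$. Here $\beta$ is a finite sum of patterns and of the products in Step 1. Choose $N$ larger than all exponents that occur, and substitute
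$$c_j=f^N\gamma_j,\qquad c'_j=f^N\gamma'_j,\qquad\gamma=(\gamma_j,\gamma_j')_j\in G=\mathbb G_m^{2n}.$$
All cubes involved, and their faces, now satisfy (Ad).

Consider such a cube $\phi$ on an open face $F^\circ$, where the free variables differ from $0$ and $1$. The coefficients of $\gamma_j$ and $\gamma_j'$ in $\phi_j$ are each identically zero or invertible on $U\times F^\circ$. If both are zero, then $\phi_j$ is $0$, or $1$, or a free variable used in no other coordinate. So $G\times U\times F^\circ$ maps smoothly to $U\times F'$ for some face $F'$ of $\square^n$.

The cycle $Z$ meets faces properly on an open neighbourhood of $T_n$. By (GP), for general $\gamma$ all the $\phi^*Z$ are therefore defined in $z_\bullet(T)$. Applying (GP) to the extensions of the faces of $Z$ shows that $\phi^*Z$ is extendable when $\phi$ is a boundary cube. Thus $Z$ is homologous to $\kappa'^*Z$ in the cokernel.

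Finally let $\phi$ be a small pattern occurring in $\kappa'$. The generic points of $\phi^*Z$ lie in no proper face. Its closure is therefore contained in the inverse image of $\mathcal V$ under
$$(x,s',s)\longmapsto\big(x,\ (\phi_j(s'))_{j\notin I},\ (c_j\text{ or }c'_j)_{j\in I},\ s\big),$$
where $s'$ denotes the M-variables. For each face $F_1\times F_2$ in the variables $(s',s)$, the resulting map $G\times U\times F_1\times F_2\to Y\times\mathbb T\times F_2$ is smooth. By Step 2 and (GP), $\phi^*Z$ is extendable for general $\gamma$. Hence $\kappa'^*Z$ is zero in the cokernel. ∎

**Proposition 3.3.** *There are compatible natural equivalences $z_\bullet(T)\simeq|L(T_\bullet)|[2q]$ and $z_\bullet(U)\simeq L(U)[2q]$.*

*Proof.* Put $Y_r=\mathbb A^q\times\Delta^r$. Let $z_{n,r}$ be the group of codimension $q$ cycles on $T_n\times Y_r$ meeting properly all products of faces of $\square^n$ and of $\Delta^r$.

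First fix $n$. On each affine open of $T_n$, Chow's moving lemma [Le1, Part I, II.3.5] says that imposing proper intersection with the faces of $\square^n$ does not change the homology of Bloch's complex. By Zariski descent, $z_{n,\bullet}$ thus computes its own Zariski hypercohomology on $T_n$. It contains the Friedlander–Suslin complex $C_\bullet z_{\rm equi}(\mathbb A^q,0)$. This inclusion is a local quasi-isomorphism, and that complex represents $\mathbb Z(q)[2q]$ [MVW, Lectures 16 and 19]. All these maps respect the cubical structure, so $z_{n,\bullet}\simeq L(T_n)[2q]$ as cubical objects.

Now fix $r$. We claim that the flat pull-back $p^*:z_\bullet(T)\to z_{\bullet,r}$ is a quasi-isomorphism. Again assume $k$ infinite. For $v\in Y_r(k)$ define
$$h_v:T_{n+1}\times Y_r\to T_n\times Y_r,\qquad(t,\tau,y)\mapsto(t,\tau y+(1-\tau)v).$$
Apply (GP) on the locus $\tau\ne1$. It shows that, on any finitely generated subcomplex and for general $v$, the operator $h_v^*$ is defined. It is a homotopy between the identity and $p^*i_v^*$, where $i_v$ is the section at $v$. Since $i_v^*p^*=\mathrm{id}$, the claim follows.

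Totalizing gives the first equivalence. The same argument on $U\times\square^\bullet$, together with homotopy invariance, gives the second. ∎

Combining these results gives the following formula, which passes to localizations of $A$.

**Corollary 3.4 (tube formula).** *There is a natural equivalence*
$$z^q(X|D,\bullet)[-2q]\simeq\operatorname{fib}\big(L(U)\to|L(T_\bullet)|\big).$$

## 4. From tubes to thickenings

From now on $A$ may be a localization of a smooth algebra. Write $K^{\rm cn}$ for connective $K$-theory. For $g=f^m$, let $P=A[gt_1,\dots,gt_n]$, a polynomial ring over $A$. There are maps of pairs
$$(B_n(g^{n+1}),J_n)\to(P,gP)\to(P,(g,gt_1,\dots,gt_n))\to(B_n(g),J_n).\tag{4.1}$$
For fixed $n$, we may therefore replace the tower $R_n(f^m)$ by the localizations of $P$ along either middle ideal. The same applies to $H_n(f^m)$ and the henselizations of $P$.

**Lemma 4.1.** *Let $F=L$ or $K^{\rm cn}$, and let $C_m=R_n(f^m)$ or $H_n(f^m)$. Then*
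$$\operatorname{fib}(F(A)\to F(C_m))\to\operatorname{fib}(F(A[1/f])\to F(C_m[1/f]))$$
*is a pro-equivalence.*

*Proof.* With $P$ in place of $C_m$, both sides vanish by homotopy invariance. By Nisnevich excision, the map remains an equivalence after localizing or henselizing $P$ along $gP$. Now use (4.1). ∎

**Lemma 4.2.** *(1) $|L(H_\bullet)|\simeq L(A/f)$.*

*(2) The map $|K^{\rm cn}(R_\bullet)|\to K(A/f)$ is bijective on $\pi_i$ for $i\ge1$ and injective on $\pi_0$.*

*Proof.* Let $C_\bullet$ be $H_\bullet$ or $R_\bullet$. Let $M_n$ be the ring of compatible families of faces $(x_i^\epsilon)$ in $C_{n-1}$ having a common image in $A/f$, with $M_0=A/f$.

We show that $C_n\to M_n$ is surjective. After subtracting an element of $A$, assume that all $x_i^\epsilon$ lie in $J_{n-1}C_{n-1}$. If $x\in J_nC_n$ has the prescribed faces in directions $<i$, then
$$x+(1-t_i)(x_i^0-\partial_i^0x)+t_i(x_i^1-\partial_i^1x)$$
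has them in directions $\le i$. It lies in $J_nC_n$, because $t_i$ multiplies the copy of $J_{n-1}$ in the other variables into $J_n$. Note also that the kernel of $C_n\to M_n$ lies in $J_nC_n$.

(1) Points of a smooth affine scheme $S$ lift along surjections with henselian kernel [El]. So $S(H_\bullet)\to S(A/f)$ has the lifting property for all $\partial\square^n\subset\square^n$, and is a cubical homotopy equivalence. Being left Kan extended, $L$ is a colimit of functors $C\mapsto\mathbb Z[S(C)]\otimes M$ with $M$ a complex. This gives (1).

(2) Since $J_nR_n$ lies in the Jacobson radical, the same argument applies to $R_\bullet$ when $S$ is a product of general linear groups. By Segal's construction, the $K$-theory spectrum of $\coprod_rBGL_r(C)$ is built from the functors $\Sigma_+^\infty S(C)$ by colimits and shifts. Its $\pi_0$ is $\mathbb Z$ and its connected cover is $\tau_{\ge1}K(C)$. Hence $|\tau_{\ge1}K(R_\bullet)|\simeq\tau_{\ge1}K(A/f)$.

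Finally, $K_0(R_n)\to K_0(A/f)$ is injective. So the face maps of $K_0(R_\bullet)$ are injective as well as split surjective, and $K_0(R_\bullet)$ is constant. ∎

For motivic cohomology we must still compare $R_\bullet$ with $H_\bullet$. We work under the following hypothesis.

(H) *$A$ is a semi-local domain, $f\ne0$ lies in its Jacobson radical, and $\operatorname{Spec}A/f$ is connected.*

Then $R_n\to H_n$ is a faithfully flat map of semi-local normal domains. Put
$$O=\{y\in\mathbb A^q:\textstyle\prod_j(1+y_j)\ne0\}\cong\mathbb G_m^q,\qquad\mathcal G(T)=\operatorname{Cor}(T,O)/\mathbb Z[0],$$
where $\operatorname{Cor}$ denotes finite correspondences.

**Proposition 4.3.** *Under (H), the map $\mathcal G(T_\bullet(f^m))\to\mathcal G(T^h_\bullet(f^m))$ is a pro-equivalence.*

*Proof.* It suffices to show that the kernel and cokernel on homology at level $f^2$ die at level $f$, since we may replace $f$ by $f^m$. Write $R,H,J$ for $R_n,H_n,J_n$ at level $f^2$, and note that $J\subset fB_n(f)$. Scalar multiplication gives a natural pairing
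$$*:\operatorname{Cor}(T,\mathbb A^1)\otimes\operatorname{Cor}(T,\mathbb A^q)\to\operatorname{Cor}(T,\mathbb A^q).$$
We use it, in the manner of Suslin's rational contraction [Su], to shrink the unwanted conjugates of a henselian correspondence towards $0$.

Since $f\tau$ lies in the Jacobson radical of $H_{n+1}(f)$, we have:

$(\dagger)$ *If $\eta$ is integral over $H_{n+1}(f)$, then $1+f\tau\eta$ is a unit.*

*The trace.* Let $Z\in\operatorname{Cor}(T_n^h(f^2),O)$ and $K=\operatorname{Frac}R$. By Zariski's main theorem, there is a finite separable extension $E/K$ inside $\operatorname{Frac}H$, and an element $h$ of the normalization $\bar R$ of $R$ in $E$, with these properties:

- $\bar R/J\bar R=R/J\times C_0$, the element $h$ maps to $(1,0)$, and $\bar R[1/h]$ is étale over $R$;
- $Z$ is defined over $\bar R[1/fh]$;
- for each codimension one face, with prime $\mathfrak p\subset R$, all primes of $\bar R$ over $\mathfrak p$ contain $h$ except one, denoted $\mathfrak q$.

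For the last property, note that the localization of $\bar R[1/h]/\mathfrak p$ along $J$ is normal and connected, hence a domain. So the property holds after replacing $h$ by a suitable multiple.

We have $\bar R\otimes_RH=H\times C$, with $h\in(1+JH)\times JC$. Choose $a$ such that $(fh)^ay_j$ and $(fh)^ay_j/(1+y_j)$ are integral over $\bar R$ on the support of $Z$. Take $N>2(a+1)[E:K]$ and put
$$e=1-(1-h^N)^N,\qquad\Phi=\operatorname{Tr}_{E/K}(e*Z).$$
As $h^N$ divides $e$, the functions $ey_j$ are integral over $R[1/f]$. Hence $\Phi\in\operatorname{Cor}(T_n(f^2),\mathbb A^q)$.

Over $H[1/f]$ we have $\Phi=e_1*Z+Z'$, where $e_1\in1+J^NH$ and $Z'$ comes from the factor $C$. At level $f$, the functions $y_j/f^{N-2a}$ on $Z'$ are integral over $H_n(f)$. By $(\dagger)$,
$$\Xi=(1+\tau(e_1-1))*Z+\tau*Z'$$
is a correspondence from $T^h_{n+1}(f)$ to $O$. For the first summand, this uses
$$1+y_j+\tau(e_1-1)y_j=(1+y_j)\Big(1+\tau(e_1-1)\frac{y_j}{1+y_j}\Big).$$
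In $\mathcal G$, the correspondence $\Xi$ restricts to $Z$ at $\tau=0$ and to $\Phi$ at $\tau=1$. In particular, by faithful flatness, $\Phi$ defines an element of $\mathcal G(T_n(f))$.

*Faces of the trace.* Suppose that a face $Z_0$ of $Z$ is defined over $T_{n-1}(f^2)$. Compute the corresponding face of $\Phi$ by the projection formula over the discrete valuation ring $R_{\mathfrak p}$. At primes containing $h$, all the $ey_j$ specialize to $0$. The prime $\mathfrak q$ is unramified. Therefore
$$\Phi|_{\rm face}\equiv[\Pi]*Z_0\pmod{\mathbb Z[0]},\tag{4.2}$$
where $\Pi\in R_{n-1}(f^2)[u]$ is the characteristic polynomial of $e$ for $\kappa(\mathfrak q)/\kappa(\mathfrak p)$, and $[\Pi]$ is its divisor.

Over $H_{n-1}(f^2)$, one root of $\Pi$ is the image of $e_1$, and the others come from $J^NC$. By normality,
$$\Pi\equiv u^b(u-1)\pmod{f^NH_{n-1}(f)},\qquad b<[E:K].$$

*The cokernel.* If $Z$ is spherical in $\mathcal G$, then so is $\Phi$ by (4.2), and hence so is $Z'$. The faces of $\Xi$ in the first $n$ directions then vanish. Thus $Z$ is homologous to $\Phi$ at level $f$.

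*The kernel.* Let $Z_0\in\mathcal G(T_{n-1}(f^2))$ be spherical, and suppose it bounds on the henselian tubes. Then it is a face of some $Z$ whose other faces vanish. By (4.2), $[\Pi]*Z_0$ bounds in $\mathcal G(T_\bullet(f))$. Put
$$\Pi_\tau=(1-\tau)u^b(u-1)+\tau\Pi .$$
By Hensel's lemma over $H_n(f)$, we have $\Pi_\tau=(u-\varepsilon)\Pi'$, with $\varepsilon\equiv1$ and $\Pi'\equiv u^b$ modulo $f^{N-1}$. By the choice of $N$, for each root $u$ either $(u-1)/f^{a+1}$ or $u/f^{a+1}$ is integral over $H_n(f)$. As above, $1+uy_j$ is then a unit on the support of $Z_0$.

So $[\Pi_\tau]*Z_0$, which is defined over $T_n(f)$, lands in $O$. It is a homology from $Z_0$ to $[\Pi]*Z_0$. ∎

**Corollary 4.4.** *Under (H), the map $|L(R_\bullet(f^m))|\to L(A/f^m)$ is a pro-equivalence.*

*Proof.* For a functor $F$, put
$$\delta F=\operatorname{cone}(|F(R_\bullet)|\to|F(H_\bullet)|),\qquad\delta^\circ F=\operatorname{cone}(|F(T_\bullet)|\to|F(T^h_\bullet)|),$$
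as towers in $m$. By Lemma 4.2, we must show that $\delta L$ is null. For $q=0$ this follows from (4.1), so assume $q\ge1$.

Let $M$ be the left Kan extension of Voevodsky's complex $C_\bullet\mathbb Z_{\rm tr}(\mathbb G_m^{\wedge q})[-q]$ from smooth $k$-algebras. The map $M\to L$ is an equivalence on semi-local ind-smooth rings [Vo1, §4]. By (4.1), $\delta M\to\delta L$ is a pro-equivalence. By Lemma 4.1, so is $\delta L\to\delta^\circ L$. Their composite factors through $\delta^\circ M$, so it suffices to show that $\delta^\circ M$ is null.

The homotopy $(y,\tau)\mapsto\tau y$ on $\Delta^r\cong\mathbb A^r$ shows that $\mathcal G(T_\bullet)\simeq\mathcal G(T_\bullet\times\Delta^r)$, and likewise for $T^h_\bullet$. Since $\mathbb Z_{\rm tr}(\mathbb G_m^{\wedge q})$ is a direct summand of $\mathcal G$, Proposition 4.3 finishes the proof. ∎

## 5. Proofs of Theorems A, B and C

All our constructions are presheaves on the affine étale $X$-schemes on which $D$ is principal. These form a basis for the Nisnevich topology, and the open ones form a basis for the Zariski topology.

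**Proof of Theorem A.** The tube formula gives natural maps
$$z^q(A|f^m,\bullet)[-2q]\longleftarrow\operatorname{fib}\big(L(A)\to|L(R_\bullet(f^m))|\big)\longrightarrow\operatorname{fib}\big(L(A)\to L(A/f^m)\big).\tag{5.1}$$
The left map is a pro-equivalence by Lemma 4.1. The right map is one on Zariski stalks at points of $D$ by Corollary 4.4, and trivially at other points. Filtered colimits give the same for Nisnevich stalks. By the description of $L$ on local rings in §2, the right term sheafifies to $\tau^{\le q}\mathbb Z(q)^{\rm mot}_{(X,mD)}$.

For the last assertion, we show that $H^i_{\rm mot}(C,\mathbb Z(q))=0$ for $i>q$ when $C$ is a local ring of a divisor with simple normal crossing support.

These groups depend only on $C_{\rm red}$. Indeed, by [EM, §1], the fibre of $\mathbb Z(q)^{\rm mot}(C)\to\mathbb Z(q)^{\rm mot}(C_{\rm red})$ is the corresponding fibre for the derived de Rham complex $L\Omega^{<q}[-1]$ in characteristic zero, and for syntomic cohomology in characteristic $p$. Both lie in degrees $\le q$, the latter by [AMMN, Theorem 5.2].

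Now let $C$ be reduced, and induct on the number of components, the smooth case being classical. Write $\operatorname{Spec}C=Z_1\cup Z_2$, with $Z_1$ one component and $Z_2$ the union of the others. Pro-cdh descent [EM, §1] gives an exact sequence of pro-groups in $r$:
$$H^{i-1}(Z_1)\oplus H^{i-1}(rZ_2)\to H^{i-1}(Z_1\cap rZ_2)\to H^i(C)\to H^i(Z_1)\oplus H^i(rZ_2).$$
The last term vanishes by induction. So does the second if $i>q+1$. If $i=q+1$, the first map is surjective by §2. ∎

**Proof of Theorem B.** On smooth schemes $Y$, $K$-theory has a natural filtration with graded pieces $\mathbb Z(q)(Y)[2q]$, whose $q$-th step is $(q-\dim Y)$-connective. Rationally it splits into Adams eigenspaces [FS, Le2; EM, §3]. Put
$$\mathcal K_D(A)=\operatorname{fib}\big(K(A[1/f])\to|K(T_\bullet)|\big).$$
By the tube formula, the induced filtration has graded pieces $z^q(A|f,\bullet)$. Since $T_n$ is a limit of smooth schemes of dimension $\dim X+n$, the $q$-th step is $(q-\dim X-1)$-connective.

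Let $K(X|D)$ be the hypercohomology of $\mathcal K_D$. For the affine assertion, use $\mathcal K_D(A)$ itself. In both cases the connectivity of the filtration tends to infinity with $q$. This gives the strongly convergent, rationally degenerate spectral sequences.

As in (5.1), there are maps
$$\mathcal K_{mD}(A)\longleftarrow\operatorname{fib}\big(K(A)\to|K^{\rm cn}(R_\bullet(f^m))|\big)\longrightarrow K(A,f^m).$$
The left map is a pro-equivalence by Lemma 4.1. By Lemma 4.2(2), the fibre of the right map has homotopy only in degrees $\le-2$. Hypercohomology preserves both properties, and nonconnective $K$-theory satisfies descent. This gives the pro-isomorphisms for $n\ge0$.

They respect weights, because the rational splitting extends by left Kan extension to the Adams decomposition of $K^{\rm cn}_{\mathbb Q}$ on all algebras [EM, §3]. ∎

**Proof of Theorem C(1).** On local ind-smooth rings, $L/\ell=\tau^{\le q}R\Gamma_{\text{ét}}(-,\mu_\ell^{\otimes q})$ by the Rost–Voevodsky theorem [Vo2]. This gives the assertion on $U$. The right side has zero stalks along $D$, so it remains to show the same for the left side.

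Let $A$ be the henselian local ring at a point of $D$. The étale cohomology of a henselian local ring is that of its residue field. By (4.1), $L(A)/\ell\to L(H_n(f^m))/\ell$ is therefore a pro-equivalence. By Lemma 4.2 and (5.1), the stalks of $\mathbb Z/\ell(q)_{X|mD}$ form a null tower.

Miyazaki's independence theorem [Mi, Theorems 1.3 and 1.4] says that the transition maps are quasi-isomorphisms with $\mathbb Z/\ell$-coefficients. Hence each stalk is zero. ∎

In characteristic $p$, define for any algebra $C$ the complex
$$\mathcal S(C)=\big[W_r\Omega^q_C\xrightarrow{F-1}W_r\Omega^q_C/dV^{r-1}\Omega_C^{q-1}\big],$$
in degrees $q$ and $q+1$. For smooth $C$ it computes $R\Gamma_{\text{ét}}(C,W_r\Omega^q_{\log})[-q]$ [CTSS, Lemme 2]. The Geisser–Levine equivalence $\mathbb Z/p^r(q)\simeq W_r\Omega^q_{\log}[-q]$ [GL] thus induces a natural map $L/p^r\to\mathcal S$. The next statement is a motivic counterpart of Morrow's results on $K$-theory [Mo].

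**Proposition 5.1.** *Under (H), the tower $H^i(L(A/f^m)/p^r)$ is null for $i\ne q$. For $i=q$ it is pro-isomorphic to $H^q\mathcal S(A/f^m)$.*

*Proof.* We first show that $|\mathcal S(H_\bullet(f^m))|\to\mathcal S(A/f^m)$ is a pro-equivalence. Let $\mathcal W$ be either term of $\mathcal S$, and let $\mathcal N_n(g)$ be the kernel of the surjection $\mathcal W(H_n(g))\to\mathcal W(A/g)$. This kernel is the image of the differential graded ideal generated by $W_r(J_nH_n)$ [GH, Lemma 1.2.2].

Put $g=f^m$, $g_1=g^{n+1}$, $e=p^{2r}$ and $u=[g_1]^{p^r}$. Then $du=0$ and $J_n(g_1^{2e})\subset g_1^eB_n(g_1)$. Moreover, $u$ divides $V^i[g_1^ey]$ for all $y$ and all $i<r$. Hence a spherical $\omega\in\mathcal N_n(g_1^{2e})$ becomes $u\omega'$ at level $g_1$.

The faces of $\omega'$ are killed by $u$. They vanish at level $g$, because by (4.1) the transition factors through an ind-smooth domain, on which $\mathcal W$ has no $u$-torsion [Il, I.3.9 and I.3.21]. Thus, at level $g$, the element $[g_1\tau]^{p^r}\omega'\in\mathcal N_{n+1}(g)$ has boundary $\pm\omega$. This proves the first claim.

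Let $\Psi$ be the cone of $L/p^r\to\mathcal S$. On semi-local ind-smooth rings it is $H^{q+1}\mathcal S[-q-1]$, by [GL]. For $r=1$, the group $H^{q+1}\mathcal S$ is invariant under quotients by henselian ideals [CMM, Proposition 4.31]. By (4.1), and dévissage in $r$ on ind-smooth rings, $\Psi(H_0)\to\Psi(H_n(f^m))$ is a pro-equivalence.

By the first claim and Lemma 4.2, the tower $\Psi(A/f^m)$ is therefore concentrated in degree $q+1$. This proves the assertion for $i\le q$. For $i>q$, use Lemma 4.2, (4.1), and the vanishing of $H^iL$ on semi-local ind-smooth rings. ∎

**Proof of Theorem C(2).** Reduce the right term of (5.1) modulo $p^r$, and map it to $\operatorname{fib}(\mathcal S(A)\to\mathcal S(A/f^m))$. On stalks, the source lies in degrees $\le q$. By [GL] and Proposition 5.1, the map is a pro-isomorphism on $H^i$ for $i\le q$. The target has no cohomology below degree $q$, and its $H^q$ is the stated kernel. ∎

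## 6. Proof of Theorem D

We use that $TCH^q(A_0,n;m)$ is a module over the ring of big Witt vectors $\mathbb W_m(k)$ [KP1, Theorem 1.3]. In characteristic $2$, which is excluded there, we need only that the group is killed by a power of $p$ depending on $m$. We verify this at the end of the section.

**Proof of (1).** By a colimit argument, assume that $A_0$ is smooth. The groups are $\mathbb Q$-vector spaces, so we work rationally. Let $\theta$ be the operator induced by $x\mapsto2x$. The *degree $w$ part* of a $\mathbb Q[\theta]$-module is its localization at $(\theta-2^w)$. The key assertion is the following.

$(\ast)$ *The group $CH^q(A_0[x]|x^\mu,n)$ is the sum of its parts of degrees $0\le w<\mu$. For $w<\mu\le\nu$, the transition from $x^\nu$ to $x^\mu$ is bijective in degree $w$.*

Let $E$ be a complex of presheaves with transfers computing $\mathbb Q(q)$-motivic cohomology, extended to localizations by colimits. Put $\Lambda_\mu=|E(T_\bullet(x^\mu))|$. The operator $(\theta-1)^2$ kills $H^*E(A_0[x^{\pm1}])$. By the tube formula, it thus suffices to prove $(\ast)$ for $H^*\Lambda_\mu$.

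*Interpolating between moduli.* Let $J_{a,b}$ be the $A_0$-span of the monomials
$$x^wt^\alpha s^\beta,\qquad\alpha\in\mathbb N^a,\quad\beta\in\mathbb N^b,\quad w\ge\max(1,\mu|\alpha|,\nu|\beta|).$$
Let $T_{a,b}$ be the localization of $\operatorname{Spec}A_0[x^{\pm1},t,s]$ at $1+J_{a,b}$. As in Lemma 3.1, its points are those admitting a valuation that is nonnegative on $A_0$ and positive on these monomials. In particular, $T_{a,0}=T_a(x^\mu)$ and $T_{0,b}=T_b(x^\nu)$.

Put $G_a=|E(T_{a,\bullet})|$. The homotopies $s_j\mapsto t_{a+1}s_j$, applied one variable at a time, give $\Lambda_\mu\simeq|E(T_{\bullet,b})|$. Hence $\Lambda_\mu\simeq|G_\bullet|$. An inverse is given by restriction along $T_{a+b}(x^\mu)\subset T_{a,b}$. So the map $G_0\to|G_\bullet|$ is the transition map $\Lambda_\nu\to\Lambda_\mu$.

*Scaling operators.* Let $\lambda_0(z)$ multiply $x$ by $z$, and let $\lambda_i(z)$ multiply $t_i$ by $z$. Let $\lambda$ be one of $\lambda_0$, $\lambda_i$, $\lambda_0\lambda_i^{-\mu}$. Then $\lambda(z)$ multiplies each of the above monomials by $z^j$ for some $0\le j\le w$.

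Suppose $\xi=\sum n_l[z_l]\in\mathbb Z[\mathbb Q^\times]$ satisfies
$$\sum n_lz_l^j=0\quad(0\le j<\nu),\qquad\prod z_l^{n_l}=1.\tag{6.1}$$
We claim that $\sum n_l\lambda(z_l)^*$ is zero on $H^*G_a$.

Write $\xi=\operatorname{div}P_1-\operatorname{div}P_0$, with $P_0,P_1$ monic of the same degree $N$. Newton's identities give $\deg(P_1-P_0)\le N-\nu$, and the constant terms agree. So the equation $P_0(z)+\tau(P_1-P_0)(z)=0$ defines a finite correspondence from $\square$ to $\mathbb G_m$.

Composing it with the action $\lambda$ carries $T_{a,b+1}$ into $T_{a,b}$, where $\tau=s_{b+1}$. To see this, take a valuation $v$ as above and a root $z$. If $v(z)\ge0$ there is nothing to check. Otherwise the equation gives $\nu v(z)\ge v(\tau)$. For a monomial $M\in J_{a,b}$ of $x$-degree $w$, it follows that
$$\nu\,v(z^jM)\ge v(M^\nu\tau^w)>0,$$
because $M^\nu\tau^w\in J_{a,b+1}$. This correspondence is the required chain homotopy.

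For $\lambda=\lambda_i$ with $i\ge1$, the action extends to $z=0$. In that case we may allow $z_l=0$ and omit the last condition of (6.1).

*Consequences.* Put $\rho=\prod_{j=1}^{\nu-1}([2]-2^j[1])$ and $\theta_i=\lambda_i(2)^*$. Taking $\xi=([2]-[1])^2\rho$ shows that the commuting operators $\theta$, $\theta_i$ and $\theta\theta_i^{-\mu}$ on $H^*G_a$ are killed by a polynomial with roots $1,2,\dots,2^{\nu-1}$. For $a=0$, this gives the first part of $(\ast)$.

In degree $w<\mu$, it forces $\theta_i$ to have only the eigenvalue $1$. There $\rho$ acts invertibly through $\lambda_i$. Taking $\xi=([1]-[0])\rho$ then gives $\lambda_i(0)^*=\mathrm{id}$ in degree $w$.

The product of the $\lambda_i(0)^*$ is the projection of $G_a$ onto its summand $G_0$. So $G_0\to G_a$ is an equivalence in degree $w$ for every $a$. Realizing in $a$ proves $(\ast)$.

*The computation.* Homotopy invariance and Goodwillie's theorem [Go], with its compatibility with weights [CHW], give
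$$K_n(A_0[x],x^\mu)^{(q)}\cong K_{n+1}(A_0[x]/x^\mu,(x))^{(q)}\cong HC_n^{(q-1)}(A_0[x]/x^\mu,(x)),$$
with cyclic homology taken over $\mathbb Q$. The last group is graded by $x$-degree $w\ge1$, and $\theta$ acts in degree $w$ by $2^w$.

For $0<w<\mu$, its degree $w$ part equals that of $HC_n^{(q-1)}(A_0[x])$. The de Rham cohomology of $A_0[x]$ vanishes in positive $x$-degree. So this part is zero unless $q=n+1$, in which case it is
$$(\Omega^n_{A_0[x]/\mathbb Q}/d\Omega^{n-1}_{A_0[x]/\mathbb Q})_w\cong\Omega^n_{A_0/\mathbb Q}.$$

The pro-isomorphism of Theorem B commutes with $\theta$, and in degree $w$ both towers are constant for $\mu>w$. Summing over $w<\mu=m+1$ proves (1). ∎

**Proof of (2).** By (1), assume $\operatorname{char}k=p$. We may also assume that $A_0$ is a domain. Put $M_m=CH^q(A_0[x]|x^m,n)$, with $n\ne q-1$.

The rings $R_\bullet$ for $(A_0[x],x)$ depend only on $(1+xA_0[x])^{-1}A_0[x]$, which satisfies (H). By (5.1) and Corollary 4.4, the tower $z^q(A_0[x]|x^m,\bullet)[-2q]$ is pro-equivalent to the fibre of the split injection $L(A_0)\to L(A_0[x]/x^m)$. Modulo $p$, this fibre is concentrated in degree $q+1$ by Proposition 5.1. Hence $\{M_m/p\}$ is null, and therefore so is $\{M_m/p^r\}$ for every $r$. Since each $M_m$ is killed by a power of $p$, the tower $\{M_m\}$ is pro-zero.

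Here is a proof of this last boundedness statement, valid for every $p$. Take $N=p^r\ge m$. An element of $1+J_n$ has no zeros on $x=0$. The tube formula and excision therefore express $M_m$ through the motivic cohomology of $\operatorname{Spec}A_0[x]\times\square^\bullet$ with supports in the zero loci of such elements.

The correspondence $x\mapsto zx$, where $z^N=\tau$, pulls back these supports to supports of the same kind. Indeed, $g(zx,t)^N\in1+J_{n+1}$ for $g\in1+J_n$, because a monomial of $J_n$ of $x$-degree $w$ contributes $x^{Nw}\tau^w$ and $N\ge m$. At $\tau=1$ this correspondence acts as multiplication by $N$. At $\tau=0$ it factors through $x=0$, where the supports are empty. Hence $NM_m=0$. ∎
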